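\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{thmtools,thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathsf{id}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}

\title{Iterated group products and the diameter of\\ random Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that with probability $1-o(1)$, two uniformly random permutations of $n$ points express every even permutation as a word of length $O(n\log^2 n)$. Thus a random Cayley graph of $S_n$ or $A_n$ has diameter $n^{1+o(1)}$. Counting gives a lower bound of $\Omega(n\log n)$, while the best earlier upper bound, due to Helfgott, Seress and Zuk [J.\ Algebra '15], is $n^2(\log n)^{O(1)}$.

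We build on a technique of Miles [ITCS '14], who used commutators to turn an unknown permutation into one with a prescribed cycle structure. Our other main tool is the evaluation of a single word at several nearly equal pairs of generators, which shows that words of length $O(n\log n)$ already take $(n!)^{1-\eps}$ distinct values.
\end{abstract}

\section{Introduction}

Many questions in \emph{group theory} and \emph{combinatorics} ask how efficiently the elements of a finite group can be written as products of generators. For the symmetric group $S_n$ and the alternating group $A_n$ the answer depends on the generators. A transposition and an $n$-cycle can require about $n^2$ factors. Kassabov \cite{Kas07} constructed generating sets of bounded size whose Cayley graphs are expanders, and which therefore require only $O(n\log n)$. For arbitrary generators, Helfgott and Seress \cite{HS14} proved a quasipolynomial bound.

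This paper concerns typical generators. By a theorem of Dixon \cite{Dix69}, two uniformly random permutations generate $A_n$ or $S_n$ with high probability, by which we always mean probability $1-o(1)$ as $n\to\infty$. The following definition measures how quickly they do so.

\begin{definition}
A \emph{word} is a sequence of letters from $\{\X,\X^{-1},\Y,\Y^{-1}\}$. For $x,y\in S_n$, the \emph{value} $w(x,y)$ of a word $w$ is the product obtained by substituting $x$ for $\X$ and $y$ for $\Y$. The \emph{ball} $B_L(x,y)$ is the set of values of all words of length at most $L$. The \emph{diameter} of the Cayley graph of $\langle x,y\rangle$ is the least $L$ with $B_L(x,y)=\langle x,y\rangle$.
\end{definition}

Since $|B_L(x,y)|\le 5^L$, a pair that generates $A_n$ or $S_n$ has diameter $\Omega(n\log n)$. Upper bounds for random pairs have been improved in a series of works. Babai and Hetyei \cite{BH92} obtained $n^{O(\log n)}$. Babai and Hayes \cite{BH05}, building on \cite{BBS04}, gave the first polynomial bound, $n^{7+o(1)}$. Schlage-Puchta \cite{Sch12} lowered this to $O(n^3\log n)$, and Helfgott, Seress and Zuk \cite{HSZ15} to $n^2(\log n)^{O(1)}$. Eberhard and Jezernik \cite{EJ22} obtained $O(n^2\log n)$ with three random generators.

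The truth is expected to be at the lower end. It is a well-known question whether random Cayley graphs of $S_n$ of bounded degree are expanders (see \cite{Lub12}), and a positive answer would imply the following.

\begin{conjecture*}
For independent uniform $x,y\in S_n$, with high probability the Cayley graph of $\langle x,y\rangle$ has diameter $O(n\log n)$.
\end{conjecture*}

Evidence comes from the action of $x$ and $y$ on $k$-tuples of points. The resulting Schreier graphs are expanders for fixed $k$ \cite{FJRST98,CGTV24}, and by work of Cassidy \cite{Cas24} for $k$ up to a small power of $n$. The Cayley graph is the case $k=n$, however, and to our knowledge the exponent of its diameter was known only to lie between $1$ and $2$.

\subsection{Our results}

We show that the exponent is $1$, by proving the conjecture up to a single factor of $\log n$.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
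There is a constant $C$ such that for independent uniform $x,y\in S_n$, with high probability every even permutation is the value at $(x,y)$ of a word of length at most $Cn\log^2 n$.
\end{restatable}

\begin{corollary}\label{cor:main}
Fix $s\ge2$, and choose $s$ elements independently and uniformly from $S_n$, or from $A_n$. With high probability, the Cayley graph of the group they generate has diameter $\Omega(n\log n)$ and $O(n\log^2 n)$.
\end{corollary}

On the way we show that at the conjectured radius, the ball has nearly full size on a logarithmic scale. Here the radius is optimal up to the constant.

\begin{restatable}{theorem}{thmgrowth}\label{thm:growth}
For every $\eps>0$ there is a constant $C_\eps$ such that for independent uniform $x,y\in S_n$, with high probability
$$|B_{C_\eps n\log n}(x,y)|\ \ge\ (n!)^{1-\eps}.$$
\end{restatable}

\paragraph{On the remaining logarithm.}
We do not prove the bound $O(n\log n)$, nor that the Cayley graph is an expander. The loss occurs in passing from Theorem \ref{thm:growth} to Theorem \ref{thm:main}. We find a subgroup of order $2^{\Theta(n)}$ whose elements are words of length $O(n\log n)$, and we cover $A_n$ by products of its conjugates. Each factor supplies only $O(n)$ of the $\Theta(n\log n)$ bits that describe a permutation, so $\Omega(\log n)$ factors are unavoidable along this route.

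\subsection{Techniques}\label{sec:techniques}

\paragraph{The quadratic bound.}
The proof in \cite{HSZ15} first finds a word whose value is a 3-cycle. This word is a high power of a short word, and has length about $n$. Conjugating it by words of length $O(\log n)$ gives every 3-cycle, and an even permutation is a product of at most $n$ of these. To do better, one must obtain many independently chosen 3-cycles for the price of one.

\paragraph{Miles's commutators.}
Our way of doing so comes from work of Miles \cite{Mil14} on the complexity of iterated products in $A_n$. There one holds a word whose value $\alpha\ne\id$ is unknown, and wants a word whose value is known. Miles takes the commutator of $\alpha$ with a permutation $\gamma$ of small support. The result depends only on what $\alpha$ does to the points moved by $\gamma$, and for a suitable $\gamma$ it is a 3-cycle or a double transposition. He then multiplies the number of small cycles, and assembles them into any desired target.

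We face a similar situation, because Theorem \ref{thm:growth} provides many short words but says nothing about any one of their values. There are two differences. In \cite{Mil14} the permutation $\gamma$ may be inserted into the word at no cost, whereas we must pay for every factor. We also need a single commutator to produce $\Omega(n)$ small cycles.

\paragraph{Permutation groups.}
Permutations of $[n]=\{1,\ldots,n\}$ act on the right. So $ig$ is the image of $i$ under $g$, and products are read from left to right. We write $[n]_k$ for the set of $k$-tuples of distinct points, on which $S_n$ acts coordinatewise. The \emph{support} of a permutation is the set of points it moves. Conjugation relabels cycles:
$$h^{-1}(a_1\ \cdots\ a_\ell)h=(a_1h\ \cdots\ a_\ell h).$$
In particular $h^{-1}zh$ depends only on the restriction of $h$ to the support of $z$. The commutator is $[\alpha,\gamma]:=\alpha^{-1}\gamma^{-1}\alpha\gamma$. Logarithms are natural.

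\paragraph{Counting short words.}
To prove Theorem \ref{thm:growth} we evaluate one word at two pairs, $(x,y)$ and $(x,\kappa y)$, where $\kappa$ has small support. The two values differ by a product of conjugates of $\kappa$, one for each occurrence of $\Y^{\pm1}$. This is a telescoping identity of the kind used in Kilian's randomization of group products \cite{Kil88}.

Suppose that by designing the word we can make the difference any even permutation. Then
$$A_n\ \subseteq\ B_L(x,\kappa y)\cdot B_L(x,y)^{-1},$$
so one of the two balls has at least $\sqrt{n!/2}$ elements. We cannot tell which one, but both pairs are uniformly distributed. With $r$ pairs in place of two, the square root improves to the power $1-1/r$.

To design the word, we insert subwords that steer each conjugate of $\kappa$ to a chosen position. These subwords must not create further conjugates of $\kappa$. We arrange this by taking $\kappa$ to be a short cycle of $x$. Then $\kappa$ commutes with $x$, so replacing $y$ by $\kappa y$ changes neither $x$ nor $y^{-1}xy$, and these two permutations suffice for steering.

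\paragraph{From many permutations to all.}
The rest of the proof has three steps.
\begin{enumerate}
\item \emph{Control a linear number of points.} (Lemma \ref{lem:shatter})

A large ball contains a family of permutations that, on some set $I$ of more than $n/3$ points, independently send each $i\in I$ to either of two places $p_i,q_i$. We know nothing about their behavior outside $I$.

\item \emph{Remove the unknown part with a commutator.} (Theorem \ref{thm:cycles})

By pigeonhole, some short word $z$ has large support contained in $I$. When we conjugate $z$, the family behaves as though we could apply any product $\gamma$ of the transpositions $(p_i\ q_i)$. So for a conjugate $\alpha$ of $z$, the commutator $[\alpha,\gamma]$ is a short word even though $\gamma$ may not be. It is a product of disjoint 3-cycles, each of which we can switch on or off.

\item \emph{Shuffle with the 3-cycles.} (\S\ref{sec:main})

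A product of $O(\log n)$ random conjugates of these elements moves any $n/2$ points to nearly uniform positions. The analysis follows that of the swap-or-not shuffle by Hoang, Morris and Rogaway \cite{HMR12}; see also \cite{MRS09}. We can then place the 3-cycles anywhere, and a bounded number of placements gives any even permutation.
\end{enumerate}

\paragraph{Organization.}
Theorem \ref{thm:growth} is proved in \S\ref{sec:count}. In \S\ref{sec:cycles} we carry out the first two steps above, and in \S\ref{sec:main} we carry out the third and deduce Theorem \ref{thm:main} and Corollary \ref{cor:main}. Throughout, $n$ is sufficiently large.

\section{Counting short words}\label{sec:count}

This section is devoted to the following theorem.

\thmgrowth*

We use strong convergence for the action on $k$-tuples. It is due to Bordenave and Collins \cite{BC19} for $k\le2$ and to Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV24} for every fixed $k$; see also \cite{Cas24}. Let $F_2$ be the free group on $\X,\Y$.

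\begin{theorem}[\cite{CGTV24}]\label{thm:strong}
Fix $k\ge1$, $\delta>0$ and $f\in\mathbb{C}[F_2]$, and let $\|f\|$ be the operator norm of $f$ on $\ell^2(F_2)$. For independent uniform $x,y\in S_n$, with high probability the operator norm of $f(x,y)$ on the functions in $\ell^2([n]_k)$ with sum zero is at most $\|f\|+\delta$.
\end{theorem}

Write $x':=y^{-1}xy$, and call $x,x^{-1},x',x'^{-1}$ the \emph{steering elements}. Each is the value of a word of length at most $3$. Let $t_k:=\lceil10(k+1)\log n\rceil$.

\begin{lemma}\label{lem:mix}
Fix $k\ge1$. With high probability over $x,y$, a product $b$ of $t_k$ independent uniform steering elements satisfies $\Pr_b[ub=v]\ge1/(2n^k)$ for all $u,v\in[n]_k$.
\end{lemma}
\begin{proof}
The elements $\X$ and $\Y^{-1}\X\Y$ do not commute, so they freely generate a subgroup of $F_2$. Let $f$ be the average of these two elements and their inverses. By Kesten's theorem \cite{Kes59}, $\|f\|=\sqrt3/2<0.9$. So with high probability the symmetric stochastic matrix $P$ of $f(x,y)$ on $[n]_k$ has norm at most $0.9$ on the functions with sum zero. As $0.9^{10}<1/e$, every entry of $P^{t_k}$ is then at least
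$$\frac1{|[n]_k|}-0.9^{t_k}\ \ge\ n^{-k}-n^{-k-1}\ \ge\ \frac1{2n^k}.\qedhere$$
\end{proof}

The next lemma involves no randomness. It says that one word can take prescribed values at $r$ related pairs, up to a common factor.

\begin{lemma}\label{lem:steer}
Let $x,y\in S_n$ and $K\ge3$. Let $\kappa_1,\ldots,\kappa_r$ be distinct cycles of $x$, with lengths in $[K,2K)$ and total length $k$. Assume that every tuple in $[n]_k$ is mapped to every other by some product of at most $D$ steering elements. Then for all $d_1,\ldots,d_r\in A_n$ there are a word $w$ of length at most $12r(3D+1)n/K$ and a permutation $g\in S_n$ such that
$$w(x,\kappa_jy)=d_j\,g\qquad\mbox{for } j=1,\ldots,r.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Fix an integer $r\ge2$ with $1/r<\eps$, and put $L:=1000r^2n\log n$. Call a pair $(x,y)$ \emph{bad} if $|B_L(x,y)|<(n!/2)^{1-1/r}$, and let $\beta$ be the probability that a uniform pair is bad. It suffices to show that $\beta\to0$. To this end fix an integer $R\ge r$. We will show that $\beta\le r/R+o(1)$, which is enough because $\beta$ does not depend on $R$.

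We first find many short cycles of similar length. For any fixed set of lengths, the numbers of cycles of $x$ with these lengths converge in distribution to independent Poisson variables, with mean $1/\ell$ for length $\ell$ (see \cite{AT92}). Hence the numbers of cycles with lengths in $[2^i,2^{i+1})$, for $2\le i\le M$, converge to independent Poisson variables with means at least $1/2$. So there is a constant $M=M(R)$ for which the following holds with probability at least $1-1/R$: for some $K\in\{4,8,\ldots,2^M\}$, the permutation $x$ has $R$ cycles with lengths in $[K,2K)$.

When this holds, choose such a $K$ and such cycles $\kappa_1,\ldots,\kappa_R$ by a rule that depends only on $x$. Otherwise put $\kappa_1=\cdots=\kappa_R=\id$. Since $y$ is independent of $x$, each pair $(x,\kappa_jy)$ is uniform, and so is bad with probability $\beta$.

Let $\mathcal{E}$ be the event that the cycles exist and that the conclusion of Lemma \ref{lem:mix} holds for $(x,y)$ and all $k\le2^{M+1}r$. Then $\Pr[\mathcal{E}]\ge1-1/R-o(1)$. We claim that when $\mathcal{E}$ occurs, fewer than $r$ of the $R$ pairs $(x,\kappa_jy)$ are bad.

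Consider any $r$ of the cycles, say $\kappa_1,\ldots,\kappa_r$. Their total length $k$ is less than $2rK$, so Lemma \ref{lem:steer} applies with $D=t_k\le20rK\log n+1$. The words it provides have length at most $L$. Apply it with $d_1=\id$ and arbitrary $d_2,\ldots,d_r\in A_n$. The resulting tuple of values $(g,d_2g,\ldots,d_rg)$ determines $d_2,\ldots,d_r$, and therefore
$$\prod_{j=1}^r|B_L(x,\kappa_jy)|\ \ge\ (n!/2)^{r-1}.$$
So these $r$ pairs are not all bad, as claimed.

The expected number of bad pairs among the $R$ is thus
$$R\beta\ \le\ (r-1)+R\cdot(1-\Pr[\mathcal{E}])\ \le\ r+o(1).\qedhere$$
\end{proof}

\subsection{Proof of Lemma \ref{lem:steer}}

Let $\ell_j$ be the length of $\kappa_j$. A \emph{placement} is a tuple $(\pi_1,\ldots,\pi_r)$ of pairwise disjoint cycles in $S_n$ in which $\pi_j$ has length $\ell_j$. We show first that one letter $\Y$ can be made to contribute any placement, and then that few placements are needed.

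\begin{lemma}\label{lem:place}
Under the assumptions of Lemma \ref{lem:steer}, let $(\pi_{t,1},\ldots,\pi_{t,r})$ be a placement for each $t=1,\ldots,s$. There are a word $w$ of length at most $(3D+1)s$ and a permutation $g$ such that $w(x,\kappa_jy)=\pi_{1,j}\pi_{2,j}\cdots\pi_{s,j}\cdot g$ for every $j$.
\end{lemma}
\begin{proof}
Each $\kappa_j$ commutes with $x$, so $(\kappa_jy)^{-1}x(\kappa_jy)=x'$. Thus if $v$ is a product of at most $D$ steering elements, there is a word of length at most $3D$ that has value $v$ at every pair $(x,\kappa_jy)$.

Let $v_1,\ldots,v_s$ be such products, to be chosen below. Let $w$ consist of the corresponding words, each followed by the letter $\Y$. Define $h_1:=v_1$ and $h_t:=h_{t-1}yv_t$ for $t>1$. Since $h_{t-1}^{-1}h_t=yv_t$, we have
\begin{equation}\label{eq:telescope}
w(x,\kappa_jy)\ =\ v_1\kappa_jy\,v_2\kappa_jy\cdots v_s\kappa_jy\ =\ (h_1\kappa_jh_1^{-1})\cdots(h_s\kappa_jh_s^{-1})\cdot h_sy.
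\end{equation}
The permutations $h_t$ and $g:=h_sy$ do not depend on $j$.

Write out the cycles $\kappa_1,\ldots,\kappa_r$ one after another to get a tuple $u\in[n]_k$. In the same way, let $u_t\in[n]_k$ list the cycles $\pi_{t,1},\ldots,\pi_{t,r}$. Choose $v_1$ to map $u_1$ to $u$. For $t=2,\ldots,s$ in turn, choose $v_t$ to map $u_th_{t-1}y$ to $u$. Then $u_th_t=u$ for every $t$, which gives $h_t\kappa_jh_t^{-1}=\pi_{t,j}$ for every $j$. The lemma now follows from (\ref{eq:telescope}).
\end{proof}

\begin{lemma}\label{lem:decompose}
For all $d_1,\ldots,d_r\in A_n$ there is a sequence of at most $12rn/K$ placements whose coordinatewise product is $(d_1,\ldots,d_r)$.
\end{lemma}
\begin{proof}
We treat one coordinate $j$ at a time. Write $d_j$ as a product of at most $n$ 3-cycles, and cut this product into consecutive runs of at most $\lfloor K/3\rfloor$ factors. As $\lfloor K/3\rfloor\ge K/5$ and $K\le n$, at most $6n/K$ runs are needed.

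The product $e$ of one run is an even permutation supported in some set $\Omega$ of $\ell_j\ge K$ points. By a theorem of Bertram \cite{Ber72}, every even permutation of $\ell$ points is a product of two $\ell$-cycles. So $e=\pi\pi'$ for two $\ell_j$-cycles $\pi,\pi'$ on $\Omega$. Since $k\le n$, we can choose pairwise disjoint cycles $\rho_i$ of length $\ell_i$ outside $\Omega$, for $i\ne j$.

Take the placement with $\pi$ in coordinate $j$ and $\rho_i$ in each other coordinate $i$, followed by the placement with $\pi'$ and $\rho_i^{-1}$. Their product is $e$ in coordinate $j$ and $\id$ in all others. Doing this for every run and every $j$ uses at most $12rn/K$ placements.
\end{proof}

Lemmas \ref{lem:place} and \ref{lem:decompose} together give Lemma \ref{lem:steer}.

\section{Many 3-cycles from one commutator}\label{sec:cycles}

Here we show that a bounded power of any large set of permutations contains a large subgroup of a known form.

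\begin{theorem}\label{thm:cycles}
Let $n$ be sufficiently large, and let $A\subseteq S_n$ satisfy $|A|\ge n^{3n/4}$. There are $m:=\lceil n/36\rceil$ pairwise disjoint 3-cycles $c_1,\ldots,c_m$ such that every element of $\langle c_1,\ldots,c_m\rangle$ is a product of at most $16$ elements of $A\cup A^{-1}$.
\end{theorem}

A \emph{cube} consists of a set $I\subseteq[n]$ and a two-element set $Q_i\subseteq[n]$ for each $i\in I$. We say that $A$ \emph{shatters} the cube if for every way of choosing one point from each $Q_i$, some $a\in A$ maps each $i\in I$ to the point chosen from $Q_i$. The following lemma is a form of the multivalued Sauer--Shelah lemma of Natarajan \cite{Nat89} and Haussler and Long \cite{HL95}. We include its short proof in \S\ref{sec:shatter}.

\begin{lemma}\label{lem:shatter}
Every nonempty set $A\subseteq S_n$ shatters at least $|A|$ cubes.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
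The number of cubes with $|I|\le n/3$ is at most $2^nn^{2n/3}<n^{3n/4}$. So $A$ shatters a cube with $|I|>n/3$. Write $Q_i=\{p_i,q_i\}$ for $i\in I$. These $2|I|$ points are distinct, since otherwise some $a\in A$ would map two points to the same place.

Next we find a permutation with large support inside $I$. The elements of $A$ have at most $n^{2n/3}$ different restrictions to $[n]\setminus I$. Hence some $A'\subseteq A$ of size at least $n^{n/12}$ consists of permutations with the same restriction. Fix $a\in A'$. The permutations $a'a^{-1}$ for $a'\in A'$ are distinct and are supported in $I$. At most ${n\choose s}s!\le n^s$ permutations move $s$ or fewer points. So one of the permutations $a'a^{-1}$, call it $z$, moves at least $n/12$ points.

A cycle of $z$ of length $\ell\ge2$ contains $\lfloor\ell/2\rfloor\ge\ell/3$ disjoint pairs of consecutive points. We can therefore choose a set $S\subseteq I$ of $m$ points moved by $z$ such that the pairs $\{i,iz\}$ for $i\in S$ are disjoint. The 3-cycles
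$$c_i:=(p_i\ \ q_i\ \ p_{iz}),\qquad i\in S,$$
are then pairwise disjoint.

For each $J\subseteq S$, pick $a_J\in A$ that maps $i\mapsto q_i$ for $i\in J$ and $i\mapsto p_i$ for $i\in I\setminus J$. Define
$$\alpha:=a_\emptyset^{-1}z\,a_\emptyset\qquad\mbox{and}\qquad\gamma_J:=\prod_{i\in J}(p_i\ \ q_i).$$
For every $i\in I$, the permutation $\alpha$ maps $p_i\mapsto p_{iz}$ and fixes $q_i$. Consequently
$$[\alpha,\gamma_J]\ =\ (\alpha^{-1}\gamma_J\alpha)\cdot\gamma_J\ =\ \prod_{i\in J}(p_{iz}\ \ q_i)\cdot\prod_{i\in J}(p_i\ \ q_i)\ =\ \prod_{i\in J}c_i.$$

It remains to express this commutator without using $\gamma_J$. The permutations $a_J$ and $a_\emptyset\gamma_J$ agree on $I$, which contains the support of $z$. So $\gamma_J^{-1}\alpha\gamma_J=a_J^{-1}za_J$, and
$$\prod_{i\in J}c_i\ =\ \alpha^{-1}\cdot\gamma_J^{-1}\alpha\gamma_J\ =\ a_\emptyset^{-1}z^{-1}a_\emptyset\cdot a_J^{-1}z\,a_J.$$
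Since $z=a'a^{-1}$, this is a product of $8$ elements of $A\cup A^{-1}$. Every element of the group generated by the $c_i$ is a product of two permutations of the form $\prod_{i\in J}c_i$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:shatter}}\label{sec:shatter}

We use induction on $|A|$. A single permutation shatters the cube with $I=\emptyset$. If $|A|>1$, choose a point $i$ on which the elements of $A$ do not all agree, and partition $A$ into the nonempty sets $A_v:=\{a\in A: ia=v\}$. By induction each $A_v$ shatters at least $|A_v|$ cubes, and none of these cubes has $i\in I$.

Consider a cube that is shattered by exactly $t\ge1$ of the sets $A_v$. Then $A$ shatters this cube. For any two of these $t$ sets, say $A_v$ and $A_{v'}$, it also shatters the extension of the cube by $Q_i:=\{v,v'\}$. This gives $1+{t\choose2}\ge t$ cubes shattered by $A$, and different original cubes give different cubes. Summing, $A$ shatters at least $\sum_v|A_v|=|A|$ cubes. \qed

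\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We now combine Theorems \ref{thm:growth} and \ref{thm:cycles} with a shuffling argument.

\thmmain*

\begin{proof}
Let $L:=C_{1/5}\,n\log n$, with $C_{1/5}$ as in Theorem \ref{thm:growth}. With high probability we have $|B_L(x,y)|\ge(n!)^{4/5}\ge n^{3n/4}$, and the conclusion of Lemma \ref{lem:mix} holds for $k=3$. Fix $x,y$ with these two properties. From now on, the \emph{length} of a permutation is the least length of a word that has it as its value at $(x,y)$.

Theorem \ref{thm:cycles} gives disjoint 3-cycles $c_1,\ldots,c_m$, with $m=\lceil n/36\rceil$, such that every element of $H:=\langle c_1,\ldots,c_m\rangle$ has length at most $16L$. We will prove the following.

\begin{claim*}
For every $q\le n/2$ and all $u,u'\in[n]_q$, some permutation of length $O(n\log^2n)$ maps $u$ to $u'$. The implied constant is absolute.
\end{claim*}

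Let us first deduce the theorem. Let $\pi$ be a product of $s\le m$ disjoint 3-cycles. Since $3m\le n/2$, the claim gives a permutation $g$ of length $O(n\log^2n)$ with $\pi=g^{-1}c_1\cdots c_s\,g$. So $\pi$ has length $O(n\log^2n)$. Any product of disjoint 3-cycles has at most $n/3\le12m$ factors, so it too has length $O(n\log^2n)$.

The identity $(a\ b)(c\ d)=(a\ b\ c)(a\ d\ c)$ shows that an even involution is a product of two permutations, each a product of disjoint 3-cycles. Now any even permutation is a product $\iota_1\iota_2$ with $\iota_1^2=\iota_2^2=\id$, where $\iota_1$ and $\iota_2$ have the same parity. If they are odd, split off one transposition from each to write $\iota_1\iota_2=\iota_1'\cdot\tau_1\tau_2\cdot\iota_2'$. Here $\iota_1',\iota_2'$ are even involutions or the identity, and $\tau_1\tau_2$ is a product of at most two 3-cycles. In all cases we have at most six factors, each a product of disjoint 3-cycles, and the theorem follows.

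\begin{proof}[Proof of Claim]
Let $T:=\lceil1000\log n\rceil$. Independently for $t=1,\ldots,T$, let $b_t$ be a product of $t_3$ independent uniform steering elements, and let $h_t$ be uniform in $H$. Put
$$g:=(b_1^{-1}h_1b_1)\cdots(b_T^{-1}h_Tb_T).$$
This permutation always has length at most $T(16L+6t_3)=O(n\log^2n)$. We will show that for every $u\in[n]_q$, the law of $ug$ is within total variation distance $1/n$ of uniform. Then $ug$ takes more than half of all values in $[n]_q$, and so does $u'g$. Hence $ug_1=u'g_2$ for two possible outcomes $g_1,g_2$ of $g$, and $g_1g_2^{-1}$ maps $u$ to $u'$.

Put a token on each point of $u$, and regard the factors of $g$ as rounds of a shuffle. In round $t$, the permutation $b_t$ determines $m$ disjoint \emph{triples}, the supports of the cycles $b_t^{-1}c_ib_t$. The permutation $h_t$ rotates each triple by an independent uniform amount. By Lemma \ref{lem:mix}, a given set of three points is one of the triples with probability at least
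\begin{equation}\label{eq:triple}
m\cdot3!\cdot\frac1{2n^3}\ \ge\ \frac1{12n^2}.
\end{equation}

Fix $j\le q$. Let $\mathcal{F}_t$ record $b_1,\ldots,b_t$ and the trajectories of tokens $1,\ldots,j-1$ through round $t$. Let $V_t$ be the set of points not occupied by these tokens after round $t$. It has size $N:=n-j+1\ge n/2$. Let $\mu_t$ be the conditional law, given $\mathcal{F}_t$, of the position of token $j$ after round $t$. It is a distribution on $V_t$, and we set
$$\Phi_t\ :=\ \sum_{v\in V_t}\Big(\mu_t(v)-\frac1N\Big)^2\ =\ \sum_{v\in V_t}\mu_t(v)^2-\frac1N.$$

Passing from $\mathcal{F}_t$ to $\mathcal{F}_{t+1}$ reveals $b_{t+1}$ and the rotations of exactly those triples that contain one of the first $j-1$ tokens. Given $\mathcal{F}_t$, this information is independent of the position of token $j$ after round $t$, and the rotations of the other triples remain uniform. So $\mu_{t+1}$ is obtained from $\mu_t$ by averaging its values over each triple contained in $V_t$, and permuting its other values.

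Averaging three numbers lowers the sum of their squares by one third of the sum of their three squared differences. Each pair of points of $V_t$ lies in $N-2$ three-element subsets of $V_t$. Also, the sum of $(\mu_t(v)-\mu_t(v'))^2$ over all unordered pairs in $V_t$ equals $N\Phi_t$. Using (\ref{eq:triple}), we get
$$\E[\Phi_t-\Phi_{t+1}\mid\mathcal{F}_t]\ \ge\ \frac1{12n^2}\cdot\frac{N-2}3\cdot N\Phi_t\ \ge\ \frac{\Phi_t}{200}.$$
As $\Phi_0\le1$, it follows that $\E[\Phi_T]\le e^{-T/200}\le n^{-5}$. By Cauchy--Schwarz, the expected total variation distance between $\mu_T$ and the uniform distribution on $V_T$ is at most $\frac12\sqrt{N\,\E[\Phi_T]}\le n^{-2}$.

The set $V_T$ is determined by the final positions of the first $j-1$ tokens. By convexity, the same bound therefore holds if we condition only on these final positions. Finally, couple $ug$ with a uniform element of $[n]_q$ one coordinate at a time. The probability that the first disagreement occurs in coordinate $j$ is at most $n^{-2}$, so the two laws are within distance $q\,n^{-2}\le1/n$.
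\end{proof}
With the claim established, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Two uniform elements of $S_n$ are both even with probability $1/4$, so Theorem \ref{thm:main} also holds for two uniform elements of $A_n$. Apply it to the first two generators. With high probability every even permutation has length $O(n\log^2n)$. If some generator is odd, one more letter gives every odd permutation. For the lower bound, a ball of radius $L$ has at most $(2s+1)^L$ elements, while the group has at least $n!/2$.
\end{proof}

\end{document}
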